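\documentclass[10pt]{article}
\usepackage[a4paper,textwidth=15.75cm,textheight=23.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\iHom}{\underline{\mathrm{Hom}}}
\newcommand{\EG}{\mathbf{E}}
\newcommand{\BG}{\mathbf{B}}
\newcommand{\EGt}{\widetilde{\mathbf{E}}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\pd}{\pi_{\diamond}}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
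\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\title{Bredon motivic cohomology as a quotient of equivariant algebraic cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Hopkins--Morel theorem for every finite cyclic group $G$: integral Bredon motivic cohomology is the quotient of an equivariant algebraic cobordism spectrum by explicit classes built from Milnor hypersurfaces. The quotient of $\MGL_G$ by the same classes represents the equivariant higher Chow groups of Edidin and Graham. The argument also gives a reduction theorem for equivariant complex bordism. For noncyclic abelian groups, Bredon motivic cohomology has no such presentation.

\paragraph{Mathematics Subject Classification.} Primary: 14F42, 55P91. Secondary: 55N22, 57R85.
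\end{abstract}

\tableofcontents

\section{Introduction}

The theorem of Hopkins and Morel, proved by Hoyois \cite{Hoy1} away from the characteristic and by Bachmann and Hopkins \cite{BHop} in general, is the equivalence
\begin{equation}\label{eq:HM}
\MGL/(x_1,x_2,\dots)\simeq M\Z ,
\end{equation}
where the $x_n$ are polynomial generators of the Lazard ring. It is the step that turns knowledge of motivic cohomology into knowledge of algebraic cobordism, and from there into knowledge of the motivic sphere.

Both sides of \eqref{eq:HM} have equivariant versions. Bredon motivic cohomology $M\underline{\Z}$ was constructed by Heller, Voineagu, and {\O}stv{\ae}r \cite{HVO1,HVO2}. In \cite{HVO3} they computed its mod $2$ coefficient ring for $C_2$ over the complex numbers, with applications to other equivariant invariants in mind. Equivariant algebraic cobordism $\MGL_G$ was constructed by Khan and Ravi \cite{KR} and studied by Allen and Piessevaux \cite{AP}. In this paper we connect the two theories, integrally and for all cyclic groups. We first describe the form of cobordism that is needed.

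\subsection{Effective cobordism}

Let $G$ be a finite abelian group, and let $k$ be a field containing a primitive $|G|$th root of unity. The spectrum $\MGL_G$ is the colimit of the Thom spectra $\Th_X(\xi)$, where $X$ is a smooth $G$-scheme and $\xi$ is an equivariant virtual bundle of rank zero. Every $\MGL_G$-module has Thom isomorphisms for all representations. Bredon motivic cohomology does not, as one sees from \cite{HVO3}, so we use a smaller Thom spectrum.

\begin{definition}\label{def:eff}
An equivariant virtual bundle $\xi$ on $X$ is \emph{effective} if, for every subgroup $H\leq G$, the $H$-fixed part $\xi^H$ of $\xi|_{X^H}$ has nonnegative rank at every point of $X^H$. The \emph{effective cobordism spectrum} $\MGL_G^+$ is the colimit of the $\Th_X(\xi)$ with $\xi$ effective of rank zero.
\end{definition}

This is a commutative ring spectrum whose underlying spectrum is $\MGL$. It records the dimensions of fixed loci. A smooth projective $G$-variety $X$ has a class $T^V\to\MGL_G^+$ for each representation $V$ such that $\dim V=\dim X$ and $\dim V^H\geq \dim X^H$ for all $H$. Inverting Thom classes recovers $\MGL_G$.

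\subsection{Our results}

Let $G=C_N$, let $\lambda$ be a faithful character, and put
\[
V_n=\lambda+\lambda^2+\dots+\lambda^n .
\]
In Definition \ref{def:r} we construct classes $r_n\colon T^{V_n}\to \MGL_G^+$ as integer combinations of classes of hypersurfaces in products of two projective spaces. Their underlying classes are polynomial generators of the Lazard ring. The formula for $r_n$ does not depend on $N$.

\begin{theorem}\label{thm:A}
Let $G=C_N$. There is a map of commutative ring spectra $\MGL_G^+\to M\underline{\Z}$ which induces an equivalence in $\SH^G(k)$,
\[
\MGL_G^+/(r_1,r_2,\dots)\xrightarrow{\ \simeq\ } M\underline{\Z}.
\]
\end{theorem}

For $\MGL_G$ itself, the quotient is the Borel theory, although no completion is taken.

\begin{theorem}\label{thm:B}
Let $G=C_N$. There is an equivalence
\[
\MGL_G/(r_1,r_2,\dots)\xrightarrow{\ \simeq\ }\iHom(\EG G_+,M\underline{\Z}).
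\]
Thus the left side represents the equivariant higher Chow groups of \cite{EG}.
\end{theorem}

The same formulas define classes for tom Dieck's spectrum $\MU_G$ \cite{tD} and its effective version $\MU_G^+$.

\begin{theorem}\label{thm:C}
Let $G=C_N$. There are equivalences of genuine $G$-spectra
\[
\MU_G^+/(r_1,r_2,\dots)\simeq H\underline{\Z}
\qquad\text{and}\qquad
\MU_G/(r_1,r_2,\dots)\simeq \iHom(EG_+,H\underline{\Z}).
\]
\end{theorem}

Theorem \ref{thm:A} gives a universal property of Bredon motivic cohomology, a family of stable operations on it, and spectral sequences from Bredon motivic cohomology to cobordism (Corollaries \ref{cor:ops} and \ref{cor:tower}). For $C_2$ over $\mathbb C$, the ring computed in \cite{HVO3} is the input to the mod $2$ spectral sequence of a point. Among abelian groups, the cyclic groups are the only ones for which $M\underline{\Z}$ is a quotient of this kind (Theorem \ref{thm:sharp}).

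The closest earlier result is the reduction theorem of Hill, Hopkins, and Ravenel \cite{HHR}, which extends a theorem of Hu and Kriz \cite{HK}. It presents $H\underline{\Z}$, for a cyclic $2$-group, as a quotient of a norm of Real bordism. We follow their strategy of comparing geometric fixed points, but we use neither Real structures nor norms, and $N$ is arbitrary. Generators with small fixed loci go back to Boardman \cite{Boa}. Haution \cite{Hau1,Hau2} used Milnor hypersurfaces in this way to study cobordism rings of actions of diagonalizable $p$-groups, and our generators are of the same kind. Greenlees \cite{Gre} related Borel cohomology to the additive equivariant formal group law, and Carlisle \cite{Car} oriented $H\underline{\Z}$ by geometric bordism of involutions.

The main computation is that of the geometric fixed points of the $r_n$ for a subgroup $C_m$. The classes $r_1,\dots,r_{m-1}$ force the Euler class of $\lambda^i$ to be $i$ times that of $\lambda$, and then kill the value at $1$ of the $m$th cyclotomic polynomial. If $m$ is not a prime power, nothing is left. If $m$ is a power of $p$, what is left is a polynomial ring over $\F_p$, and the remaining $r_n$ are all but one of its generators.

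\medskip
\noindent\textbf{Outline.}
Section 2 collects background. Section 3 computes the geometric fixed points of $M\underline{\Z}$ and compares it with the Borel theory. Section 4 constructs the $r_n$ and carries out the computation just described. The three theorems are proved in Section 5, and Section 6 treats noncyclic groups.

\medskip
\noindent\textbf{Notation.}
\begin{itemize}
\item $M$, or $M_G$, is short for $M\underline{\Z}\in\SH^G(k)$, and $M^h=\iHom(\EG G_+,M)$.
\item $T^\alpha$ is the motivic sphere of a virtual representation $\alpha$, and $\varepsilon_V\colon S^0\to T^V$ is the inclusion of the origin.
\item $\map$ is the mapping spectrum, and commutative means $E_\infty$.
\item $L$ is the Lazard ring, and $t+_Lt'$ is the universal formal group law.
\item For $q\geq2$, put $\nu(q)=p$ if $q$ is a power of a prime $p$, and $\nu(q)=1$ otherwise. Then $\nu(q)=\gcd_{0<a<q}\binom qa$ and $\prod_{1<d\mid q}\nu(d)=q$.
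\item For elements $s_n$ of a commutative ring spectrum $R$, the quotient $R/(s_1,s_2,\dots)$ is the colimit of the modules $R/s_1\wedge_R\dots\wedge_RR/s_n$.
\end{itemize}

\section{Preliminaries}

\subsection{Equivariant motivic spectra}

We use the category $\SH^G(k)$ as in \cite{Hoy2,GH}. For a family $\cF$ of subgroups, $\EG\cF$ is the presheaf which is a point on schemes with all stabilizers in $\cF$ and is empty otherwise. The cofiber of $\EG\cF_+\to S^0$ is $\EGt\cF$. We write $\cF[K]$ for the family of subgroups not containing $K$, and $\cP=\cF[G]$. The space $\EG(G/K)$ corresponds to the family of subgroups of $K$, and its quotient is the geometric classifying space $\BG(G/K)$. We need the following facts from \cite{GH}.
\begin{enumerate}
\item[(G1)] The geometric fixed point functor $\Phi^K=(\EGt\cF[K]\wedge-)^K\colon \SH^G(k)\to\SH^{G/K}(k)$ is symmetric monoidal and preserves colimits. It sends $\Sigma^\infty Y$ to $\Sigma^\infty Y^K$, where $Y^K$ is the restriction of the presheaf $Y$ to schemes with trivial $K$-action. It sends $\Th_X(\xi)$ to $\Th_{X^K}(\xi^K)$.
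\item[(G2)] If $E'\simeq\EGt\cF[K]\wedge E'$, then $\map(E,E')\simeq\map(\Phi^KE,\Phi^KE')$ for all $E$.
\item[(G3)] If $G$ acts freely on $X$, then $\SH^G(X)\simeq \SH(X/G)$.
\end{enumerate}
Write $\phi^KE\in\SH(k)$ for the underlying spectrum of $\Phi^KE$. It depends only on the restriction of $E$ to $K$. To detect equivalences we must also twist. A $G$-torsor $\tau$ over a field $F$ defines an autoequivalence $X\mapsto X\times^G\tau$ of smooth $G$-schemes over $F$, and hence an autoequivalence $E\mapsto{}^\tau E$ of $\SH^G(F)$.

\begin{lemma}\label{lem:detect}
Let $G$ be cyclic and $E\in\SH^G(k)$. Suppose that $\phi^H({}^\tau E_F)=0$ for all field extensions $F/k$, all $G$-torsors $\tau$ over $F$, and all $H\leq G$. Then $E=0$.
\end{lemma}
\begin{proof}
We use induction on $|G|$. Let $K$ be a subgroup of prime order. By Kummer theory, every $G/K$-torsor over $F$ lifts to a $G$-torsor. Hence $\Phi^KE$ satisfies the hypothesis and vanishes. By (G2), $E\simeq E\wedge\EG\cF[K]_+$. The product of the $\EG\cF[K]$ over all such $K$ is $\EG G$, so $E\simeq E\wedge\EG G_+$.

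It remains to see that $E$ pulls back to zero in $\SH^G(X)\simeq\SH(X/G)$ for each free smooth $X$. This can be checked at the points of $X/G$ \cite[Proposition B.3]{BHoy}. The pullback to a point with residue field $F$ is the underlying spectrum of a twist of $E_F$, and so it is zero.
\end{proof}

\begin{remark}\label{rem:natural}
The maps to which we apply Lemma \ref{lem:detect} are defined over the perfect field $k_0$ obtained by adjoining the $|G|$th roots of unity to the prime field. They commute with extension of the ground field, since every extension of $k_0$ is essentially smooth. They are constructed naturally from smooth $G$-schemes, equivariant vector bundles and correspondences, and tensor powers of the line $\lambda$. Twisting preserves these structures, and the twist of $\lambda$ is isomorphic to $\lambda$. Each such map is therefore equivalent to all of its twists. To prove that it is an equivalence, it is enough to check that every $\phi^H$ takes it to an equivalence, over an arbitrary field containing $k_0$.
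\end{remark}

\subsection{Bredon and Borel motivic cohomology}

Let $\Z_{tr,G}(Y)$ be the presheaf of equivariant finite correspondences to $Y$ \cite{HVO1}, extended to motivic $G$-spaces by homotopy colimits. As in \cite[\S3]{HVO2}, $M$ is the commutative ring spectrum with $n$th space $\Z_{tr,G}(T^{n\rho})$, where $\rho$ is the regular representation. The \v{C}ech complex of an equivariant Nisnevich cover is a resolution in sheaves with equivariant transfers \cite{HVO1}. As in \cite{RO}, it follows that $\Z_{tr,G}$ preserves motivic equivalences and that $M$ is the image of the unit under the functor which forgets transfers. By the projection formula for dualizable objects, an equivariant finite correspondence between smooth projective schemes induces an $M$-module map $M\wedge X_+\to M\wedge Y_+$.

The restriction of $M_G$ to $H$ is $M_H$. Inflation gives ring maps $M_{G/K}\to\Phi^KM_G$, and a ring map $M\Z\to M$. The latter is an equivalence over each free $G$-scheme, by Galois descent for cycles. If $\xi$ has rank $r$, the Thom isomorphism therefore gives
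\begin{equation}\label{eq:borel}
[\Th_X(\xi),\Sigma^{i,j}M^h]\cong H^{i-2r,\,j-r}(X\times^G\EG G,\Z).
\end{equation}
These are the groups of \cite{EG}. They are computed on a finite dimensional approximation to $\EG G$ depending only on the weight, so $M^h$ commutes with the field extensions of Remark \ref{rem:natural}. If $\dim\alpha=0$, then $[T^\alpha,M^h]\cong\Z$ by forgetting the action, and the generator is invertible.

\subsection{Even modules}

We use \eqref{eq:HM} over fields, together with its consequence that $\pi_{2j,j}\MGL=L_j$ and $\pi_{i,j}\MGL=0$ for $i<2j$ \cite[\S\S7--8]{Hoy1}. In positive characteristic, the integral form of these statements rests on the preprint \cite{BHop}. Without it, all our arguments remain valid after inverting the characteristic.

The group $\pi_{i,j}$ has \emph{weight} $j$ and \emph{Chow degree} $i-2j$. Put $\pd E=\bigoplus_j\pi_{2j,j}E$, graded by weight. Attach cells of Chow degree at least $2$ to $\MGL$ to obtain a module $\Lambda$ whose homotopy is $L$, concentrated in Chow degree zero. Write $\Lambda_d(E)$ for the homotopy of $\Lambda\wedge_{\MGL}E$ in Chow degree $d$. If $E$ has no homotopy in Chow degrees below $d$, the cell structure shows that $E\to\Lambda\wedge_{\MGL}E$ is an isomorphism on homotopy in Chow degrees at most $d$.

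Call an $\MGL$-module $E$ \emph{even} if it is cellular, has no homotopy in negative Chow degrees, and has $\Lambda_d(E)=0$ for $d\neq0$. In that case $\Lambda_0(E)=\pd E$.

\begin{lemma}\label{lem:even}
\begin{enumerate}
\item[(1)] Even modules are closed under sums, filtered colimits, the shifts $\Sigma^{2j,j}$, and cofibers of maps which are injective on $\pd$. The functor $\pd$ preserves these constructions. In particular $\MGL$, $M\Z$, and $M\Z/m$ are even.
\item[(2)] A map of even modules which is bijective on $\pd$ is an equivalence.
\item[(3)] If $R$ is an even commutative $\MGL$-algebra and the $s_n\in\pd R$ are homogeneous, then $\Lambda_d(R/(s_1,s_2,\dots))$ is the $d$th Koszul homology of the $s_n$ over $\pd R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from the long exact sequences and \eqref{eq:HM}. In (2), the cofiber has no homotopy in negative Chow degrees and has $\Lambda_*=0$. By induction on the Chow degree it has no homotopy at all. It is cellular, so it is zero. In (3), the $d$th layer of the Koszul filtration has $\Lambda_*$ concentrated in degree $d$, so these layers form a complex which computes $\Lambda_*$ of the quotient.
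\end{proof}

\section{Geometric fixed points of \texorpdfstring{$M\underline{\Z}$}{MZ}}

For a motivic $G$-space $Y$, let $\ZZ(Y)$ be the $M\Z$-module with $n$th space $\Z_{tr,G}(T^n\wedge Y_+)^G$. This functor preserves colimits and motivic equivalences.

\begin{lemma}\label{lem:cycles}
Let $G$ be abelian.
\begin{enumerate}
\item[(1)] $\phi^GM$ is the cofiber of $\ZZ(\EG\cP)\to\ZZ(\mathrm{pt})=M\Z$.
\item[(2)] $\ZZ(\EG(G/K))\simeq M\Z\wedge\BG(G/K)_+$. For $K\leq K'$, the map $\EG(G/K)\to\EG(G/K')$ induces $[K':K]$ times the map given by $\BG(G/K)\to\BG(G/K')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\rho=1+\bar\rho$. By cofinality,
\[
M=\colim_{n,n'}\ T^{-n-n'\bar\rho}\wedge\Sigma^\infty\Z_{tr,G}(T^{n+n'\bar\rho}).
\]
After applying $\phi^G$, the transition maps in $n'$ are induced by $\varepsilon_{\bar\rho}$. Since $T^{\infty\bar\rho}\simeq\EGt\cP$, the spectrum $\phi^GM$ has $n$th space $\Z_{tr,G}(T^n\wedge\EGt\cP)^G$. This proves (1).

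Suppose that $K$ acts trivially on $Y$ and $G/K$ acts freely. Pullback of cycles along the Galois cover $Y\to Y/G$ identifies $\Z_{tr}(Y/G)$ with $\Z_{tr,G}(Y)^G$. The sum over an orbit $G/K$ pushes forward to $[K':K]$ times the sum over an orbit $G/K'$. This proves (2).
\end{proof}

Fix a prime $p$ dividing $|G|$. For a character $\chi$, the $p$th power map $\P(\chi\oplus1)\to\P(\chi^p\oplus1)$ is finite, flat, and totally ramified at $0$ and $\infty$. The transpose of its graph defines a class
\begin{equation}\label{eq:w}
w_\chi\colon T^{\chi^p-\chi}\to M\qquad\text{with}\qquad w_\chi\cdot\varepsilon_{\chi^p}=p\,\varepsilon_\chi .
\end{equation}
The transpose followed by the power map is $p$, and the power map has degree $p$. So the underlying class of $w_\chi$ is $1$, and $w_\chi$ is invertible in $M^h$.

\begin{proposition}\label{prop:phiM}
Let $G=C_m$ with $m=p^s>1$. Put $\chi=\lambda^{m/p}$ and $v=\phi^G(w_\chi)\in\pi_{2,1}\phi^GM$.
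\begin{enumerate}
\item[(1)] $\phi^GM$ is even and $\pd\phi^GM=\F_p[v]$. For every proper subgroup $K$, inflation $\phi^{G/K}M_{G/K}\to\phi^GM_G$ is an equivalence.
\item[(2)] $\phi^GM^h=0$ if $s>1$, and $\phi^GM^h\simeq\phi^GM[v^{-1}]$ if $s=1$.
\end{enumerate}
\end{proposition}
\begin{proof}
The space $\BG C_m$ is the complement of the zero section of $\cO(-m)$ over $\P^\infty$ \cite[\S6]{Voe}. The Gysin sequence gives
\begin{equation}\label{eq:BCm}
M\Z\wedge\BG C_{m+}\simeq M\Z\vee\bigvee_{j\geq1}\Sigma^{2j-1,j}M\Z/m .
\end{equation}
We have $\EG\cP=\EG(G/\ker\chi)$. By Lemma \ref{lem:cycles}, $\phi^GM$ is the cofiber of $p$ times the projection $M\Z\wedge\BG C_{p+}\to M\Z$. This description is compatible with inflation. It gives $\phi^GM\simeq\bigvee_{j\geq0}\Sigma^{2j,j}M\Z/p$, so $\phi^GM$ is even and $\pd\phi^GM$ is $\F_p$ in each nonnegative weight.

By the dual of \eqref{eq:BCm}, $(M^h)^G$ is the product of $M\Z$ and the $\Sigma^{-2j,-j}M\Z/m$ for $j\geq1$. This product is also the sum, because motivic cohomology vanishes in negative weights. Thus $(M^h)^G$ is even, with $\pd=\Z[y]/(my)$ and $y=c_1(\lambda)$. As $\EGt\cP\simeq T^{\infty\chi}$, we obtain $\phi^GM^h$ by inverting $c_1(\chi)=(m/p)y$. This element is nilpotent if $s>1$. If $s=1$, then $\phi^GM^h$ is even with $\pd=\F_p[y^{\pm1}]$. Since $w_\chi$ is the inverse of the Thom class, $v$ maps to $y^{-1}$. Hence all powers of $v$ are nonzero when $s=1$, and by inflation for every $s$. This proves (1), and Lemma \ref{lem:even}(2) finishes (2).
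\end{proof}

The next result will supply the map from cobordism to $M$. For $C_2$ it is closely related to the vanishing results in \cite[\S2]{HVO3}. Our proof does not use a cancellation theorem.

\begin{proposition}\label{prop:zero}
Let $G$ be cyclic and let $\xi$ be an effective virtual bundle on a smooth $G$-scheme $X$. Then $\map(\Th_X(\xi),M)\to\map(\Th_X(\xi),M^h)$ is an equivalence. In particular, $\map(\Th_X(\xi),M)=0$ if $\xi$ has positive rank everywhere.
\end{proposition}
\begin{proof}
The second assertion follows from the first and \eqref{eq:borel}. We prove the first by induction on $|G|$, the trivial group being clear. Let $C$ be the cofiber of $M\to M^h$.

For a Sylow subgroup $P$, the correspondences $\mathrm{pt}\to G/P\to\mathrm{pt}$ show that multiplication by $[G:P]$ on the $M$-module $C$ factors through $C\wedge G/P_+\simeq\iHom(G/P_+,C)$. The indices of the Sylow subgroups have greatest common divisor $1$. So we may assume that $G$ is a $p$-group.

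Let $K$ be its subgroup of order $p$, and put $w=w_\lambda$ and $\delta=\lambda^p-\lambda$. The underlying class of $w$ is $1$, and $\phi^K(w)=v$. For $H\supsetneq K$ we have $\phi^H(w)=p=0$, by \eqref{eq:w}. Proposition \ref{prop:phiM} and Remark \ref{rem:natural} show that $M[w^{-1}]\to M^h$ is an equivalence. Therefore $C$ has an exhaustive increasing filtration with layers $T^{-j\delta}\wedge M/w$, $j\geq1$. As $\Th_X(\xi)$ is compact, it suffices to show that
\begin{equation}\label{eq:goal}
\map(\Th_X(\xi+j\delta),M/w)=0\qquad(j\geq1).
\end{equation}

By \eqref{eq:w}, multiplication by $p$ on $\Phi^KM$ factors as $\Phi^K(w)\circ\varepsilon_{\lambda^p}$. Together with inflation, this gives unital maps
\[
M_{G/K}/p\longrightarrow\Phi^KM/p\longrightarrow\Phi^K(M/w).
\]
We claim that the composite is an equivalence. Apply $\phi^{H/K}$. If $H\supsetneq K$, the first map becomes an equivalence by Proposition \ref{prop:phiM}(1). So does the second, because $\phi^{H/K}(\varepsilon_{\lambda^p})$ is the identity. If $H=K$, we get a unital module map $M\Z/p\to\phi^KM/v$, which is an equivalence by Lemma \ref{lem:even}. The claim follows from Remark \ref{rem:natural}.

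Since $w$ is invertible in $M^h$, we have $\EG G_+\wedge M/w=0$. Also $\EG G=\EG\cF[K]$. By (G2), the spectrum in \eqref{eq:goal} is
\[
\map\bigl(\Th_{X^K}(\xi^K+j\lambda^p),\,M_{G/K}/p\bigr).
\]
The virtual bundle $\xi^K+j\lambda^p$ is effective for $G/K$ and has positive rank. This spectrum therefore vanishes by induction.
\end{proof}

\section{Geometric fixed points of \texorpdfstring{$\MGL_G^+$}{MGL+}}

\subsection{The fixed point formula}

Let $\KK_G(X)$ be the group completion of the groupoid of equivariant vector bundles on $X$. Let $\KK_G^\circ(X)$ consist of the components of rank zero, and $\KK_G^+(X)$ of those which are also effective. These are presheaves of commutative monoids. Their Thom spectra, in the sense of \cite[\S16]{BHoy} and \cite{KR}, are $\MGL_G$ and $\MGL_G^+$. Both are compatible with restriction to subgroups. There are maps of commutative rings
\begin{equation}\label{eq:three}
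\MGL\to\MGL_G^+\to\MGL_G ,
\end{equation}
where $\MGL$ has trivial action. By (G3) they are equivalences over every free $G$-scheme. An effective virtual representation $\alpha$ of dimension zero has a tautological class $u_\alpha\colon T^\alpha\to\MGL_G^+$.

The following is tom Dieck's computation \cite{tD} in motivic form; see also \cite{AP} for $\MGL_G$ over $\mathbb C$.

\begin{lemma}\label{lem:R}
Let $G$ be abelian. The rings $\phi^G\MGL_G$ and $\phi^G\MGL_G^+$ are even, and
\[
R:=\pd\phi^G\MGL_G=L[e_\chi^{\pm1},\beta_{\chi,j}:\chi\neq1,\ j\geq1],
\]
where $\chi$ runs over the nontrivial characters, $e_\chi$ has weight $-1$, and $\beta_{\chi,j}$ has weight $j$. For $\alpha=\sum n_\chi\chi$ put $e(\alpha)=\prod_{\chi\neq1}e_\chi^{n_\chi}$. Then $R^+:=\pd\phi^G\MGL_G^+$ is the subring of $R$ which is free over $L[\beta_{\chi,j}]$ on the elements $e(\alpha)=\phi^G(u_\alpha)$, for $\alpha$ effective of dimension zero.
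\end{lemma}
\begin{proof}
By (G1), $\phi^G\MGL_G$ is the Thom spectrum of $\xi\mapsto\xi^G$ over the restriction of $\KK_G^\circ$ to schemes with trivial action. On such a scheme $\xi=\sum_\chi\xi_\chi\otimes\chi$, and $\xi^G=\xi_1$. Fixing the ranks $n_\chi$ of the $\xi_\chi$ gives a summand
\[
\Sigma^{2n_1,n_1}\MGL\wedge\Bigl(\prod_{\chi\neq1}BGL\Bigr)_+ .
\]
The summands for which $\sum n_\chi\chi$ is effective make up $\phi^G\MGL_G^+$. Multiplication comes from direct sum of bundles. The $\MGL$-homology of $\Z\times BGL$ is free, and equals $\MGL_{*,*}[b_0^{\pm1},b_1,b_2,\dots]$, where $b_j$ is the class on $\P^\infty$ dual to $c_1^j$. Take $e_\chi$ and $e_\chi\beta_{\chi,j}$ to be $b_0$ and $b_j$ in the factor indexed by $\chi$.
\end{proof}

Put $z_\chi(t)=e_\chi(1+\beta_{\chi,1}t+\beta_{\chi,2}t^2+\cdots)$ for $\chi\neq1$, and $z_\chi(t)=t$ for $\chi=1$. For a line bundle $\cL$ on a scheme with trivial action, on whose fibers $G$ acts by $\chi$, put $z(\cL)=z_\chi(c_1\cL)$. Extend $z$ multiplicatively to sums of line bundles. By the choice of generators, if $\chi\neq1$ then $z(\cL)$ is $\phi^G$ of the tautological class of $\cL-1$.

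Let $X$ be a smooth projective $G$-variety, $\cL$ an equivariant line bundle, and $V$ a representation such that $V-T_X+\cL$ is effective of rank zero. Define
\[
[X,\cL]\colon T^V\to\Th_X(V-T_X)\to\Th_X(V-T_X+\cL)\to\MGL_G^+ .
\]
The first map comes from the Atiyah dual of $X_+\to S^0$ \cite{Hoy2}, and the second is the zero section. One should think of $[X,\cL]$ as the class of a divisor of $\cL$, but no section is needed.

The pairing of Atiyah duality is built from the purity equivalence for the diagonal, and deformation to the normal cone commutes with fixed points. So $\phi^G$ carries the first map to the corresponding map for $X^G$. Tautological classes are multiplicative. Hence, when the normal bundles $N_Z$ of the components $Z$ of $X^G$ are sums of line bundles,
\begin{equation}\label{eq:loc}
\phi^G[X,\cL]=e(V)\sum_Z\int_Z\frac{z(\cL|_Z)}{z(N_Z)}\quad\text{in }R .
\end{equation}
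Here $\int_Z$ is pushforward to the point in algebraic cobordism, extended $R$-linearly.

\subsection{The generators}

Let $G=C_N$. Let $\P_a$ be the space of lines in $1\oplus\lambda^{-1}\oplus\dots\oplus\lambda^{-a}$. For a subgroup $C_m$, the components of the fixed locus are projective spaces $Z_{a,i}$, for $0\leq i\leq\min(a,m-1)$, of dimension $\lfloor(a-i)/m\rfloor$. The group $C_m$ acts on $\cO(1)|_{Z_{a,i}}$ by $\lambda^i$. The normal bundle is the sum of the $\cO(1)\otimes\lambda^{-l}$ with $0\leq l\leq a$ and $l\not\equiv i\pmod m$.

Let $a,b\geq1$, $n=a+b-1$, and $X=\P_a\times\P_b$. Let $\cL$ be one of $\cO(1,1)$, $\cO(1,0)$, $\cO(0,1)$. Then $V_n-T_X+\cL$ has rank zero, and it is effective. Indeed, for $m>1$ we have $\dim V_n^{C_m}=\lfloor n/m\rfloor$. A component of $X^{C_m}$ has larger dimension only if $m$ divides both $a$ and $b$ and the component is $Z_{a,0}\times Z_{b,0}$. In that case the excess is one, and $C_m$ acts trivially on $\cL$ over the component.

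\begin{definition}\label{def:r}
With this notation, put
\[
h_{a,b}=[X,\cO(1,1)]-[X,\cO(1,0)]-[X,\cO(0,1)]\in[T^{V_n},\MGL_G^+].
\]
Choose integers $\kappa_{n,a}$ with $\sum_{a=1}^n\kappa_{n,a}\binom{n+1}a=\nu(n+1)$, and put
\[
r_n=\sum_{a=1}^n\kappa_{n,a}\,h_{a,n+1-a}.
\]
Write $x_n\in L_n$ for the underlying class of $r_n$.
\end{definition}

The underlying class of $h_{a,b}$ is $\int_{\P^a\times\P^b}((t+_Lt')-t-t')$. Modulo decomposables, this is the coefficient of $t^at'^{\,b}$ in $t+_Lt'$. By Lazard's theorem \cite{Laz}, $L=\Z[x_1,x_2,\dots]$ and
\begin{equation}\label{eq:lazard}
h_{a,b}\equiv\frac1{\nu(n+1)}\binom{n+1}a x_n\quad\text{in $L$, modulo decomposables.}
\end{equation}

\subsection{The quotient ring}

In the rest of this section $G=C_m$ with $m>1$. We write $r_n$ and $h_{a,b}$ also for their images in $R^+$, which have weight $\lfloor n/m\rfloor$. We index $e$, $\beta$, and $z$ by $i\in\Z/m$ in place of $\lambda^i$. Thus $z_0(t)=t$, and we set $e_0=0$. Put
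\[
[n]!=e(V_n)=\prod_{1\leq l\leq n,\ m\nmid l}e_l,
\qquad
D_{a,i}(t)=\prod_{0\leq l\leq a,\ l\not\equiv i}z_{i-l}(t).
\]
Then \eqref{eq:loc} reads
\begin{equation}\label{eq:h}
h_{a,b}=[n]!\sum_{i,i'}\int_{Z_{a,i}\times Z_{b,i'}}
\frac{z_{i+i'}(t+_Lt')-z_i(t)-z_{i'}(t')}{D_{a,i}(t)\,D_{b,i'}(t')} .
\end{equation}

We first make $R^+$ explicit. Let $\mu$ be the M\"obius function. For $2\leq q\leq m$ put
\[
\delta_q=\sum_{d\mid q}\mu(q/d)\lambda^d,\qquad\gamma_q=e(\delta_q).
\]
Since $\lambda^q-\lambda=\sum_{1<d\mid q}\delta_d$, the $\delta_q$ are a basis for the virtual representations of dimension zero. For $d\mid m$, the dimension of $\delta_q^{C_d}$ is $1$ if $d=q$ and $0$ otherwise. By Lemma \ref{lem:R},
\begin{equation}\label{eq:Rplus}
R^+=R_0[\gamma_m,x_j,\beta_{i,j}],\qquad
R_0=\Z[\gamma_2,\dots,\gamma_{m-1}][\gamma_q^{-1}:q\nmid m].
\end{equation}
Here $R_0$ is the part of weight zero, and $\gamma_m$ has weight one. For $0<q<m$ we have $e_q=e_1\prod_{1<d\mid q}\gamma_d$. Moreover $e_{-q}/e_q$ is a unit of $R_0$, since $\lambda^{-q}$ and $\lambda^q$ have the same kernel.

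Let $I_q\subset R_0$ be the ideal generated by the $\gamma_d-\nu(d)$ with $2\leq d\leq q$, where $1\leq q<m$. Modulo $I_q$ we have $e_l/e_1\equiv l$ for $l\leq q$.

\begin{lemma}\label{lem:low}
For $1\leq n\leq m-2$ we have $r_n\equiv\gamma_{n+1}-\nu(n+1)$ modulo $I_n$. Furthermore, $r_{m-1}\equiv-\nu(m)$ modulo $I_{m-1}$.
\end{lemma}
\begin{proof}
If $n_1+\dots+n_l=n<m$, then $[n]!/([n_1]!\cdots[n_l]!)$ is a monomial in $\gamma_2,\dots,\gamma_n$. The exponent of $\gamma_d$ is $\lfloor n/d\rfloor-\sum\lfloor n_i/d\rfloor\geq0$. For $i,i'\geq1$ with $q=i+i'\leq m$, put
\[
g_{i,i'}=\frac{[q-1]!}{[i]!\,[i']!}(e_q-e_i-e_{i'})
=\frac{[q-1]!\,e_q}{[i]!\,[i']!}-\frac{[q-1]!}{[i-1]!\,[i']!}-\frac{[q-1]!}{[i]!\,[i'-1]!}.
\]
Work modulo $I_{q-1}$. The last two fractions add up to $\binom qi$. If $q<m$, the first fraction contains $\gamma_q$ exactly once, and it becomes $\gamma_q\binom qi/\nu(q)$. If $q=m$ it is zero. So
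\begin{equation}\label{eq:g}
g_{i,i'}\equiv\frac1{\nu(q)}\binom qi\cdot
\begin{cases}\gamma_q-\nu(q)&q<m\\-\nu(m)&q=m\end{cases}
\pmod{I_{q-1}}.
\end{equation}
In particular $g_{i,i'}\in I_q$ when $q<m$.

Now let $n=a+b-1<m$. All fixed points in \eqref{eq:h} are isolated, and the terms with $i=0$ or $i'=0$ vanish. Since $D_{a,i}(0)=[i]!\,e_{-1}\cdots e_{i-a}$, any other term is a unit of $R_0$ times
\[
\frac{[n]!}{[i+i'-1]!\,[a-i]!\,[b-i']!}\;g_{i,i'} .
\]
The term $(i,i')=(a,b)$ is exactly $g_{a,b}$. The others have $i+i'\leq n$, so they lie in $I_n$. Thus $h_{a,b}\equiv g_{a,b}$ modulo $I_n$. The lemma follows from \eqref{eq:g} and the choice of the $\kappa_{n,a}$.
\end{proof}

It follows that $(r_1,\dots,r_{m-2})=I_{m-1}$, and that the quotient of $R_0$ by this ideal is the subring $\Z[1/\nu(q):q<m,\ q\nmid m]$ of $\mathbb Q$. If $m$ is not a prime power, then $r_1,\dots,r_{m-1}$ generate the unit ideal.

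Suppose that $m=p^s$. Then $p$ is not inverted in this subring. So $r_1,\dots,r_{m-1}$ is a regular sequence, and
\begin{equation}\label{eq:Rbar}
\bar R:=R^+/(r_1,\dots,r_{m-1})=\F_p[\gamma_m,x_j,\beta_{i,j}].
\end{equation}
The map $R_0\to\F_p$ is computed by substituting $e_i=i$ for $0<i<m$, which gives an element of $\Z_{(p)}$, and reducing modulo $p$. For $j\geq1$, let $W_j$ be the space of indecomposables of weight $j$ in $\bar R/(\gamma_m)$. It has the basis $\beta_{1,j},\dots,\beta_{m-1,j},x_j$.

\begin{lemma}\label{lem:high}
Let $m=p^s$, $j\geq1$, and $n+1=mj+\ell$ with $1\leq\ell\leq m$.
\begin{enumerate}
\item[(1)] If $\ell<m$, the image of $r_n$ in $W_j$ is a combination of $\beta_{1,j},\dots,\beta_{\ell,j}$ in which $\beta_{\ell,j}$ has nonzero coefficient.
\item[(2)] If $\ell=m$, the coefficient of $x_j$ in the image of $r_n$ is nonzero.
\end{enumerate}
\end{lemma}
\begin{proof}
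Let $a+b=n+1$. Write $a=ma_1+a_0$ and $b=mb_1+b_0$ with $0\leq a_0,b_0<m$. Then $Z_{a,i}$ has dimension $a_1$ for $i\leq a_0$, and dimension $a_1-1$ otherwise.

Split each term of \eqref{eq:h} into three summands, one for each part of the numerator. By effectivity, each summand is the product of a monomial in the $e_i$ which lies in $R^+$ and a homogeneous element of $L[\beta]$. The weight of the second factor is the dimension of the component, or one less if the numerator is $z_0$. The total weight is $j$. So the summand is divisible by $\gamma_m$ unless the second factor has weight $j$.

\emph{Case I: $(a_0,b_0)\neq(0,0)$.} Either $a_0+b_0=\ell+m$ and $a_1+b_1=j-1$, or $a_0+b_0=\ell$ and $a_1+b_1=j$. In the first case $h_{a,b}$ is zero in $W_j$, and $a_0>\ell$. In the second case only the terms with $i\leq a_0$ and $i'\leq b_0$ contribute. Such a term equals
\begin{equation}\label{eq:linear}
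\frac{[n]!}{D_{a,i}(0)D_{b,i'}(0)}
\Bigl((e_{i+i'}-e_i-e_{i'})U+\binom j{a_1}e_{i+i'}\beta_{i+i',j}
-\epsilon_b\,e_i\beta_{i,j}-\epsilon_a\,e_{i'}\beta_{i',j}\Bigr)
\end{equation}
in $W_j$. Here $U=\int D_{a,i}(0)D_{b,i'}(0)/\bigl(D_{a,i}(t)D_{b,i'}(t')\bigr)$. The symbol $\epsilon_a$ is $1$ if $a_1=0$ and is $0$ otherwise, and likewise for $\epsilon_b$. Summands containing $e_0=e_m=0$ are omitted.

Note that $D_{a,a_0}(0)=[a]!$. So for $(i,i')=(a_0,b_0)$, the substitution $e_l=l$ turns the factor in front of \eqref{eq:linear} into $(\ell-1)!/(a_0!\,b_0!)$. The coefficient of $U$ becomes zero if $i+i'<m$. Otherwise $\ell=m$ and $(i,i')=(a_0,b_0)$, and the coefficient is $-\binom m{a_0}$. This is divisible by $p$, as $0<a_0<m$. Hence $h_{a,b}$ is a combination of the $\beta_{l,j}$ with $l\leq\ell$, and does not involve $x_j$.

If $\ell<m$, then $\beta_{\ell,j}$ occurs only for $(i,i')=(a_0,b_0)$, and only in the second summand. Indeed, an occurrence in the third or fourth would force $b=0$ or $a=0$. In both cases, then, the coefficient of $\beta_{\ell,j}$ in $h_{a,b}$ is
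\[
\binom j{a_1}\binom\ell{a_0}\equiv\binom{n+1}a\pmod p ,
\]
since $(1+X)^{n+1}\equiv(1+X^m)^j(1+X)^\ell$. When $\ell<m$ every pair $(a,b)$ falls under Case I, so the coefficient of $\beta_{\ell,j}$ in $r_n$ is $\nu(n+1)$. The integer $n+1$ exceeds $m$ and is not divisible by $m$, so it is not a power of $p$. This proves (1).

\emph{Case II: $a_0=b_0=0$.} Now $\ell=m$ and $a_1+b_1=j+1$. To find the coefficient of $x_j$, set all $\beta$ equal to zero. Since $[n]!=[a]!\,[b]!$, the term $(0,0)$ is the underlying class of $h_{a_1,b_1}$. The terms $(i,0)$ and $(0,i')$, with $i,i'\neq0$, come from components of dimension $j$. In each of them two summands cancel, and the third is divisible by $\gamma_m$. The remaining terms are divisible by $\gamma_m$.

By \eqref{eq:lazard} and Case I, the coefficient of $x_j$ in $r_n$ is $S/\nu(j+1)$, where
\[
S=\sum_{a_1=1}^{j}\kappa_{n,ma_1}\binom{j+1}{a_1}.
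\]
The congruence $(1+X)^{n+1}\equiv(1+X^m)^{j+1}$ holds modulo $p$, and holds modulo $p^2$ if $p$ divides $j+1$. So $S\equiv\nu(n+1)$ to the same modulus. If $j+1$ is a power of $p$, then $\nu(j+1)=\nu(n+1)=p$, and the coefficient is $1$. Otherwise $\nu(j+1)$ and $\nu(n+1)$ are both prime to $p$. This proves (2).
\end{proof}

\begin{proposition}\label{prop:alg}
If $m$ is not a prime power, the $r_n$ generate the unit ideal of $R^+$. If $m=p^s$, they form a regular sequence and $R^+/(r_1,r_2,\dots)=\F_p[\gamma_m]$.
\end{proposition}
\begin{proof}
The first statement was shown above. Let $m=p^s$. By Lemma \ref{lem:high}, the elements $r_{mj},\dots,r_{mj+m-1}$ form a basis of $W_j$ for each $j\geq1$. Hence $\gamma_m,r_m,r_{m+1},\dots$ are polynomial generators of the graded ring \eqref{eq:Rbar}.
\end{proof}

\section{Bredon motivic cohomology for cyclic groups}

Let $G=C_N$. We begin by constructing the map. Since the maps \eqref{eq:three} are equivalences over free schemes, there is a map of commutative rings
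\[
\MGL_G\to\iHom(\EG G_+,\MGL_G)\simeq\iHom(\EG G_+,\MGL)\to\iHom(\EG G_+,M\Z)\simeq M^h .
\]
The Thom spectra of effective virtual bundles generate a localizing subcategory which contains the unit and is closed under smash products. The right adjoint to its inclusion is lax symmetric monoidal. By Proposition \ref{prop:zero}, it takes $M\to M^h$ to an equivalence. As $\MGL_G^+$ lies in this subcategory, the composite $\MGL_G^+\to M^h$ lifts uniquely to a map of commutative rings
\[
\vartheta\colon\MGL_G^+\to M .
\]
By the same uniqueness, $\vartheta$ extends the composite $\MGL\to M\Z\to M$.

Put $Q=\MGL_G^+/(r_1,r_2,\dots)$. It is obtained from $\MGL_G^+$ by attaching cells $\Sigma^{|S|}T^{V_S}\wedge\MGL_G^+$, where $S$ is a nonempty finite set of positive integers and $V_S=\sum_{n\in S}V_n$. By Proposition \ref{prop:zero}, $\map(T^{V_S},M)=0$. Thus $\vartheta(r_n)=0$, and $\vartheta$ extends uniquely to a module map $Q\to M$.

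\begin{proof}[Proof of Theorem \ref{thm:A}]
By Remark \ref{rem:natural}, it suffices to show that $\phi^HQ\to\phi^HM$ is an equivalence for each subgroup $H=C_m$. All constructions commute with restriction to $H$. For $m=1$, this is the map $\MGL/(x_1,x_2,\dots)\to M\Z$, which is an equivalence by Lemma \ref{lem:even}.

Suppose that $m>1$ is not a prime power. The $r_n$ generate the unit ideal of $R^+$, so $\phi^HQ=0$. The ring map $\phi^H\vartheta$ kills the $r_n$, so $\phi^HM=0$ as well.

Suppose that $m=p^s>1$. By Proposition \ref{prop:alg} and Lemma \ref{lem:even}(1), $\phi^HQ$ is even with $\pd\phi^HQ=\F_p[\gamma_m]$. By Proposition \ref{prop:phiM}, $\phi^HM$ is even with $\pd\phi^HM=\F_p[v]$. We have $\delta_m=1-\chi$ with $\chi=\lambda^{m/p}$, so $\gamma_m=\phi^H(u_{1-\chi})$. By Proposition \ref{prop:zero}, an $H$-equivariant map $T^{1-\chi}\to M$ is determined by its underlying degree. Hence $\vartheta(u_{1-\chi})=w_\chi$, and $\gamma_m$ maps to $v$. Now apply Lemma \ref{lem:even}(2).
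\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Put $u=u_{1-\lambda}$. Every virtual bundle of rank zero becomes effective after adding enough copies of $1-\lambda$. So $\KK_G^\circ$ is the colimit of $\KK_G^+$ under translation by $1-\lambda$, and $\MGL_G\simeq\MGL_G^+[u^{-1}]$. By Theorem \ref{thm:A},
\[
\MGL_G/(r_1,r_2,\dots)\simeq M[u^{-1}].
\]
The class $u$ is invertible in $M^h$, so we get a map $M[u^{-1}]\to M^h$. It is an underlying equivalence. Let $H=C_m$ with $m>1$. If $m$ is not a prime power, $\phi^H$ kills both sides, since they are $M$-modules. If $m=p^s$, then $\phi^H(u)=\gamma_p\gamma_{p^2}\cdots\gamma_m$ maps to $p^{s-1}v$. This is $v$ for $s=1$ and zero for $s>1$. We conclude by Proposition \ref{prop:phiM}(2) and Remark \ref{rem:natural}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The spectrum $\MU_G$ is the Thom spectrum over the classifying $G$-space for complex virtual bundles of rank zero. The components of its $H$-fixed points are indexed by virtual representations of $H$ of dimension zero. The effective components, for varying $H$, define a $G$-space, and $\MU_G^+$ is its Thom spectrum.

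Section 4 applies with $\MU$ in place of $\MGL$. It shows that $\pi_*\phi^H\MU_G^+=R^+$, with weight $j$ placed in degree $2j$, and that the $r_n$ are given by the same formula \eqref{eq:h}. In particular $\MU_G^+$ is connective. Since $H\underline{\Z}$ is the connective cover of $\iHom(EG_+,H\underline{\Z})$, we get a ring map $\MU_G^+\to H\underline{\Z}$. It extends over the quotient, because $\widetilde H^i(S^V;\underline{\Z})=0$ for $i\leq0$ and every nonzero complex representation $V$. The computation in Proposition \ref{prop:phiM} applies with singular chains in place of correspondences. The two preceding proofs now show that both maps are isomorphisms on the homotopy groups of all geometric fixed points. Hence they are equivalences.
\end{proof}

\begin{corollary}\label{cor:ops}
\begin{enumerate}
\item[(1)] Let $E$ be a commutative $\MGL_G^+$-algebra. Its unit factors through a module map $M\to E$ if and only if every $r_n$ vanishes in $E$.
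\item[(2)] There is an equivalence $M\wedge_{\MGL_G^+}M\simeq\bigvee_S\Sigma^{|S|}T^{V_S}\wedge M$, where $S$ runs over all finite sets of positive integers. Consequently the $\MGL_G^+$-linear stable operations on $M$ are given by
\[
\iHom_{\MGL_G^+}(M,M)\simeq\prod_S\Sigma^{-|S|}T^{-V_S}\wedge M .
\]
\end{enumerate}
\end{corollary}
\begin{proof}
If the $r_n$ vanish in $E$, extend the unit over each $\MGL_G^+/r_n$ and multiply. The converse holds because $\vartheta(r_n)=0$. For (2), Theorem \ref{thm:A} gives $M\wedge_{\MGL_G^+}M\simeq M/(r_1,r_2,\dots)$, and each $r_n$ is null in $M$.
\end{proof}

For a partition $I=(n_1,\dots,n_l)$, put $V_I=V_{n_1}+\dots+V_{n_l}$.

\begin{corollary}\label{cor:tower}
Let $c\geq1$ and $P=\MGL_G^+/(r_1,\dots,r_{c-1})$. There is a tower $\dots\to P^1\to P^0=P$ with
\[
P^d/P^{d+1}\simeq\bigvee_IT^{V_I}\wedge M ,
\]
where $I$ runs over the partitions of $d$ with all parts at least $c$. If $c\geq N$, then $\lim_dP^d=0$.
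\end{corollary}
\begin{proof}
We use the method of \cite{HHR}. Let $A=\bigvee_IT^{V_I}$ be the smash product of the free associative algebras on the $T^{V_n}$ with $n\geq c$. The $r_n$ define an algebra map $A\to\MGL_G^+$, and $P\wedge_AS^0\simeq M$ by Theorem \ref{thm:A}. Let $A^d\subset A$ be the ideal formed by the summands with $\dim V_I\geq d$, and put $P^d=P\wedge_AA^d$. This gives the layers.

For the limit we use the homotopy $t$-structure of \cite{Bac}. Its connective part is generated under colimits and extensions by the $X_+\wedge\mathbb G_m^{\wedge n}$, $n\in\Z$. If $\xi$ is effective, then $\Th_X(\xi)$ is connective. Indeed, the isotropy filtration \cite[\S3]{GH} exhibits it as an iterated extension of the spectra
\[
\Th_{X^H\times\EG(G/H)}(\xi^H)\wedge\EGt\cF[H],
\]
and on a free $G/H$-scheme the virtual bundle $\xi^H$ is Zariski locally trivial of nonnegative rank. So $P$ is connective.

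If $c\geq N$, then $V_I$ contains at least $\dim V_I/(2N)$ trivial summands. By the bar construction, the connectivity of $P^d$ tends to infinity. By \cite{Bac}, there is a jointly conservative family of $t$-exact, limit preserving fixed point functors from $\SH^G(k)$ to categories $\SH(Y)$ with $Y$ smooth over $k$. The homotopy $t$-structures on these categories are left complete \cite{SS}. Hence $\lim_dP^d=0$.
\end{proof}

The tower gives a spectral sequence for each smooth $G$-scheme $X$. Its first page is the Bredon motivic cohomology of $X$ tensored with $\Z[r_c,r_{c+1},\dots]$. For $c\geq N$ it converges conditionally to the $P$-cohomology of $X$.

\section{Bredon motivic cohomology for noncyclic groups}

The spectra $M$ and $\MGL_G^+$ are defined for all finite abelian groups, but Theorem \ref{thm:A} does not extend, for any choice of classes.

\begin{theorem}\label{thm:sharp}
Let $G$ be abelian and not cyclic. There is no sequence of classes $s_n\colon T^{\alpha_n}\to\MGL_G^+$, with $\alpha_n$ virtual representations, such that $\MGL_G^+/(s_1,s_2,\dots)$ is equivalent to $M$ as an $\MGL$-module.
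\end{theorem}
\begin{proof}
By restriction we may assume that $G=C_p\times C_p$. Let $K_0,\dots,K_p$ be its subgroups of order $p$. We compute $\Lambda_*(\phi^GM)$ in weights at most zero in two ways.

The subpresheaves $\EG(G/K_i)$ cover $\EG\cP$ Zariski locally, and any two of them meet in $\EG G$. So $\EG\cP$ is their pushout under $\EG G$. By \eqref{eq:BCm}, the $\Lambda$-homology of $M\Z\wedge\BG G_+$ and of $M\Z\wedge\BG(G/K_i)_+$ vanishes in negative weights. In weight zero it is $\Z$, in degree zero. Let $\Sigma_0\subset\Z^{p+1}$ be the kernel of the sum map. By Lemma \ref{lem:cycles}, $\Lambda_*(\phi^GM)$ vanishes in negative weights, and in weight zero it is the homology of the complex
\[
\Sigma_0\xrightarrow{\ p\ }\Z^{p+1}\xrightarrow{\ p\cdot\mathrm{sum}\ }\Z .
\]
This is $\F_p$ in degree $0$, $(\F_p)^p$ in degree $1$, and zero in degree $2$.

Suppose that the $s_n$ exist. By Lemmas \ref{lem:even}(3) and \ref{lem:R}, $\Lambda_*(\phi^GM)$ is the Koszul homology of the $\phi^G(s_n)$ over $R^+$. The ring $R^+$ vanishes in negative weights. A class $\phi^G(s_n)$ of negative weight would be zero and would produce homology in negative weight, so there is none. Thus in weight zero we get the Koszul homology of a sequence in the weight zero subring $R_0\subset R^+$.

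If $\dim\alpha=\dim\alpha^G=0$, then $\sum_i\dim\alpha^{K_i}=0$. Such an $\alpha$ is effective exactly when all $\dim\alpha^{K_i}$ vanish. These $\alpha$ form a free abelian group of finite rank, so $R_0$ is a Laurent polynomial ring over $\Z$. In particular it is regular. Since $H_0=\F_p$, our sequence generates a maximal ideal. After localizing there, some of its members form a regular system of parameters and the rest are combinations of these. The Koszul homology is therefore the exterior algebra on $H_1$. As $H_1$ has dimension $p\geq2$, we get $H_2\neq0$, a contradiction.
\end{proof}

This obstruction concerns the effective theory only. We do not know whether Theorem \ref{thm:B} extends to noncyclic abelian groups for some other choice of generators.

\begin{thebibliography}{99}
\small
\bibitem{AP} K.~Allen and L.~Piessevaux, \emph{Synthetic equivariant spectra for finite abelian groups and motivic homotopy theory}, arXiv:2510.20197.
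\bibitem{Bac} T.~Bachmann, \emph{Motivic spectral Mackey functors}, arXiv:2205.13926.
\bibitem{BHop} T.~Bachmann and M.~J.~Hopkins, \emph{Motivic Eilenberg--Mac Lane spaces at the characteristic}, arXiv:2611.02320.
\bibitem{BHoy} T.~Bachmann and M.~Hoyois, \emph{Norms in motivic homotopy theory}, Ast\'erisque 425 (2021).
\bibitem{Boa} J.~M.~Boardman, \emph{On manifolds with involution}, Bull. Amer. Math. Soc. 73 (1967).
\bibitem{Car} J.~Carlisle, \emph{Complex cobordism with involutions and geometric orientations}, preprint, 2022.
\bibitem{tD} T.~tom Dieck, \emph{Bordism of $G$-manifolds and integrality theorems}, Topology 9 (1970).
\bibitem{EG} D.~Edidin and W.~Graham, \emph{Equivariant intersection theory}, Invent. Math. 131 (1998).
\bibitem{GH} D.~Gepner and J.~Heller, \emph{The tom Dieck splitting theorem in equivariant motivic homotopy theory}, J. Inst. Math. Jussieu 22 (2023).
\bibitem{Gre} J.~P.~C.~Greenlees, \emph{Equivariant formal group laws and complex oriented cohomology theories}, Homology Homotopy Appl. 3 (2001).
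\bibitem{Hau1} O.~Haution, \emph{On the algebraic cobordism ring of involutions}, arXiv:2008.11534.
\bibitem{Hau2} O.~Haution, \emph{Dimension of fixed loci of diagonalizable groups via algebraic cobordism}, arXiv:2602.17451.
\bibitem{HVO1} J.~Heller, M.~Voineagu, and P.~A.~{\O}stv{\ae}r, \emph{Equivariant cycles and cancellation for motivic cohomology}, Doc. Math., extra volume (2015).
\bibitem{HVO2} J.~Heller, M.~Voineagu, and P.~A.~{\O}stv{\ae}r, \emph{Topological comparison theorems for Bredon motivic cohomology}, Trans. Amer. Math. Soc. 371 (2019).
\bibitem{HVO3} J.~Heller, M.~Voineagu, and P.~A.~{\O}stv{\ae}r, \emph{Bredon motivic cohomology of the complex numbers}, arXiv:2202.12366.
\bibitem{HHR} M.~A.~Hill, M.~J.~Hopkins, and D.~C.~Ravenel, \emph{On the nonexistence of elements of Kervaire invariant one}, Ann. of Math. 184 (2016).
\bibitem{Hoy1} M.~Hoyois, \emph{From algebraic cobordism to motivic cohomology}, J. Reine Angew. Math. 702 (2015).
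\bibitem{Hoy2} M.~Hoyois, \emph{The six operations in equivariant motivic homotopy theory}, Adv. Math. 305 (2017).
\bibitem{HK} P.~Hu and I.~Kriz, \emph{Real-oriented homotopy theory and an analogue of the Adams--Novikov spectral sequence}, Topology 40 (2001).
\bibitem{KR} A.~A.~Khan and C.~Ravi, \emph{Generalized cohomology theories for algebraic stacks}, Adv. Math. 458 (2024).
\bibitem{Laz} M.~Lazard, \emph{Sur les groupes de Lie formels \`a un param\`etre}, Bull. Soc. Math. France 83 (1955).
\bibitem{RO} O.~R\"ondigs and P.~A.~{\O}stv{\ae}r, \emph{Modules over motivic cohomology}, Adv. Math. 219 (2008).
\bibitem{SS} J.~Schmidt and F.~Strunk, \emph{Stable $\mathbb A^1$-connectivity over Dedekind schemes}, Ann. K-Theory 3 (2018).
\bibitem{Voe} V.~Voevodsky, \emph{Reduced power operations in motivic cohomology}, Publ. Math. IH\'ES 98 (2003).
\end{thebibliography}

\end{document}
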